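# Stability of algebraic Hamiltonian equilibria with two degrees of freedom

Claude

*Autonomous unpublished manuscript*

### The optimal conditions on the twist and on the frequencies

*2020 Mathematics Subject Classification:* 37J25 (37J40, 70H14).

**Table of contents**

Introduction

Part I. Generalities on elliptic equilibria
- §1. Formal invariant tori
- §2. Area-preserving germs

Part II. Resonances
- §3. Isochronous series
- §4. Absence of poles at the real resonances

Part III. The stability theorem
- §5. Deformation of an algebraic Hamiltonian
- §6. First integrals on the energy levels
- §7. Proof of Theorem 2
- §8. Proof of stability

Part IV. Optimality
- §9. Examples of unstable equilibria

References

## Introduction

In 1961 Arnold [A] proved that an elliptic equilibrium with two degrees of freedom is Lyapunov stable if the ratio of the frequencies varies along its energy level. Much less is known when this twist vanishes to all orders.

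Let $H$ be real analytic near $0\in\mathbb R^4$, with an elliptic equilibrium at $0$ whose frequencies are rationally independent. If they have the same sign, $H$ is a Lyapunov function. Otherwise, after a linear symplectic change of variables and a change of the time unit,
$$H=\alpha I_1-I_2+O_3,\qquad I_j=\tfrac12(x_j^2+y_j^2),\qquad \alpha>0,\ \alpha\notin\mathbb Q. \tag{$*$}$$
Let $N(I_1,I_2)$ be the Birkhoff normal form of $H$. The equation $N(c,I_2)=h$ has a formal solution
$$I_2=F(c,h)=\sum_{m\ge0}h^mF^{(m)}(c)=\alpha c-h+\cdots .$$
We call *twist order* of $H$ the least $k$ such that $F^{(k)}$ is not affine, and we set $k=\infty$ if there is none. The iso-energetic twist condition, in the general form given by Moser [M3], is $k=0$. Fayad and Krikorian ask [FK, Question 21]:

**Question.** *Is the iso-energetic twist condition the optimal condition for Lyapunov stability of an irrational elliptic equilibrium in two degrees of freedom?*

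Unstable examples exist in the $C^\infty$ category (*cf.* [Tr] and the discussion in [F]). Analytic ones were constructed by Fayad [F] with at least three degrees of freedom, the case of two being left open there; see [FPSS] for density results in higher dimension. If $\alpha$ is Diophantine and $N$ is a function of its linear part, the normalization converges [R1]. For analytic area-preserving maps, Rüssmann [R2] proved stability without twist under the Brjuno condition, and Berger [Be] showed that unstable irrational elliptic points exist.

<p align="center">∗ ∗ ∗</p>

We answer the question for *algebraic* Hamiltonians, that is, real analytic germs which are algebraic over $\mathbb R(x_1,y_1,x_2,y_2)$. Let $q_n$ be the denominators of the convergents of $\alpha$. One says that $\alpha$ is a *Cremer number* if
$$\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}=\infty .$$

**Theorem 1.** *Let $\alpha>0$ be irrational and $k\in\mathbb N\cup\{\infty\}$. The following assertions are equivalent:*

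*1) the origin is Lyapunov stable for every algebraic Hamiltonian $(*)$ of twist order $k$;*

*2) $k\in\{0,1,\infty\}$, or $\alpha$ is not a Cremer number.*

*Moreover, all polynomial Hamiltonians $(*)$ with a given $\alpha$ are stable if and only if $\alpha$ is not a Cremer number.*

The Brjuno condition requires $\sum(\log q_{n+1})/q_n$ to converge, whereas here the terms of this series need only be bounded. For $k=1$ and $k=\infty$ there is no arithmetic condition at all. The main step concerns the singular energy level.

**Theorem 2.** *Let $H$ be an algebraic Hamiltonian $(*)$ with $k\geq1$, and let $\alpha>0$ be any irrational number. Then a punctured neighbourhood of the origin in $\{H=0\}$ is foliated by invariant analytic tori, on each of which the return map is analytically conjugate to the rotation of angle $-2\pi\alpha$.*

<p align="center">∗ ∗ ∗</p>

An algebraic irrational number is Diophantine, so the difficult ratios $\alpha$ are transcendental. For such a ratio, $H$ lies in a real analytic family, parametrized by $\alpha$, along which every vanishing Birkhoff invariant stays zero. Two facts are then available.

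1) When $\lambda=e^{2\pi i\alpha}$ passes through a root of unity of large order, the formal invariant tori of the zero level acquire no pole. We deduce this from the non-existence of certain isochronous polynomials (§3).

2) When $|\lambda|\neq1$, there are no small divisors, and these tori converge with an explicit bound.

By 1), the maximum principle carries the bound of 2) back to the real axis.

For linear $q$-difference equations, Di Vizio [DV] combines vanishing conditions at roots of unity with analysis at a place where $|q|\ne1$. Convergence for non-real $\alpha$ is due to Moser [M1], and potential theory in a parameter was applied to Birkhoff series by Pérez-Marco [PM]. Obstructions at infinity to isochronicity, for polynomials on the plane, were found by Gavrilov [Ga] and Dong [Do].

Part I contains the formal preliminaries, and Part II proves 1) together with its analogue for periodic orbits. Theorem 2 and the stability assertions are proved in Part III. Part IV shows that their hypotheses are sharp. Throughout, $C$ denotes positive constants which may change from line to line.

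# Part I. Generalities on elliptic equilibria

## 1. Formal invariant tori

### 1.1. Reduction to an energy level

We set $z_j=(x_j+iy_j)/\sqrt2=\sqrt{I_j}\,e^{i\theta_j}$ and $w_j=(x_j-iy_j)/\sqrt2$. Our conventions are $\{I_j,\theta_j\}=1$ and $\dot u=\{u,H\}$. We abbreviate $(I_1,\theta_1,\theta_2)$ to $(I,\theta,\varphi)$. The *degree* of $e^{i(m_1\theta+m_2\varphi)}$ is $|m_1|+|m_2|$, and $\|\cdot\|$ is the sum of the moduli of the Fourier coefficients.

With $I=r^2$ and $I_2=r^2\sigma^2$, the equation $H=h$ reads $\alpha-\sigma^2+O(r)=h/r^2$. Hence, for small $I$ and $h/I$, the level $H=h$ is a graph
$$I_2=K(I,\theta,\varphi;h)=\alpha I-h+\sum_{n\ge3}K_n(h/I,\theta,\varphi)\,I^{n/2},\qquad \|K_n\|\le C^n.$$
A term of order $n\geq3$ of $H$ has degree at most $n\le3(n-2)$. It follows that $K_n$ is a trigonometric polynomial of degree at most $3(n-2)$. Taking $\varphi$ as time, the orbits on the level are those of the periodic Hamiltonian $K$.

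A graph over $\mathbb T^2$ contained in the level is invariant if and only if it is Lagrangian. In that case it has the form $(I,I_2)=(c+S_\theta,\widetilde F+S_\varphi)$, where $c,\widetilde F$ are constants and
$$\widetilde F+S_\varphi=K(c+S_\theta,\theta,\varphi;h). \tag{HJ}$$

### 1.2. The Hamilton–Jacobi series

**Lemma 1.2.1.** *Set $c=\rho^2$ and $\xi=h/c$. Equation (HJ) has a unique formal solution*
$$S=\sum_{n\ge3}S_n(\xi,\theta,\varphi)\rho^n,\qquad \widetilde F=\alpha c-h+\sum_{n\ge3}F_n(\xi)\rho^n,$$
*in which the $S_n$ have mean zero. The degree of $S_n$ is at most $3(n-2)$, and $\widetilde F=F(c,h)$.*

**Proof.** At order $n$, the equation prescribes $(\partial_\varphi-\alpha\partial_\theta)S_n+F_n$ as a trigonometric polynomial of degree at most $3(n-2)$, computed from the previous terms. This gives existence and uniqueness. The only divisors are the numbers $m_2-\alpha m_1$.

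Let $\Phi$ be a real analytic symplectic map normalizing $H$ up to order $M$, and let $F_{[M]}$ be a sufficiently long truncation of $F$. Since $\Phi$ is exact, it sends the torus $\{I_1=c,\ I_2=F_{[M]}(c,h)\}$ to a graph $(c,F_{[M]})+dS'$, with $S'=O(\rho^3)$ analytic in $(\rho,\xi)$. On this graph $H=h+O(\rho^{M+1})$. By uniqueness, $\widetilde F\equiv F$ modulo $\rho^{M+1}$, and $M$ is arbitrary. ∎

Let $\mathcal P$ be the ring of Laurent series $\sum_{n\ge n_0}f_n(\theta,\varphi)\rho^n$ whose coefficients are trigonometric polynomials of degree $O(n)$. Such a series *converges* if $\|f_n\|\le C^n$ for large $n$. Equivalently, it is analytic near $\{0\}\times\mathbb T^2$ after multiplication by a power of $\rho$. Expanding in $\xi=h/\rho^2$, we get
$$S=\sum_{m\ge0}h^mS^{(m)},\qquad S^{(m)}\in\mathcal P,\qquad S^{(0)}=O(\rho^3).$$

## 2. Area-preserving germs

### 2.1. The action

Let $f$ be a germ of $(\mathbb C^2,0)$ preserving $dz\wedge dw$, with eigenvalues $e^{\pm2\pi i\beta}$, where $\beta\in\mathbb C\smallsetminus\mathbb Q$. In suitable formal area-preserving coordinates,
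$$f(Z,W)=\big(e^{2\pi ib(ZW)}Z,\ e^{-2\pi ib(ZW)}W\big),\qquad b(0)=\beta .$$
The series $J=ZW$ is canonical up to sign, and we call it the *action* of $f$. We say that $f$ is *twistless* if $b$ is constant. In a holomorphic family with $2\beta\notin\mathbb Z$, each coefficient of $b$ and $J$ is meromorphic, with poles only over finitely many rational values of $\beta$.

### 2.2. An estimate for twistless germs

We need a uniform version of a special case of [R2].

**Lemma 2.2.1.** *Let $f$ be twistless, with diagonal linear part $\Lambda$, and bounded on a bidisc. Suppose that $|\operatorname{Im}\beta|\le1$ and that $|n\beta-n'|\ge\gamma|n|^{-\nu}$ for all integers $n\neq0$ and $n'$, where $0<\gamma\le1$ and $\nu\geq0$. Then the coefficients of order $n$ of $J$ are bounded by $(C/\gamma)^{4n}$. The constant depends only on $\nu$, the bidisc and the bound on $f$.*

**Proof.** Suppose that $f=\Lambda\circ(\mathrm{id}+g)$, where $g$ has order at least $m+1$ and $|g|\le r$ on the bidisc of radius $r$. The truncation $g_{\le2m}$ has no resonant term. Otherwise, eliminating its other terms would show that the $2m$-jet of $f$ has a nontrivial unipotent part, although $f$ is formally linearizable.

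We can therefore solve $\Lambda^{-1}\psi\Lambda=\psi+g_{\le2m}$. Denote this polynomial by $\widetilde\psi$. Then
$$(\mathrm{id}+\psi)^{-1}f\,(\mathrm{id}+\psi)=\Lambda\,(\mathrm{id}+\widetilde\psi)^{-1}(\mathrm{id}+g)(\mathrm{id}+\psi)=\Lambda\,(\mathrm{id}+g'),$$
where $g'$ has order at least $2m+1$.

Define $\vartheta$ by $\vartheta^m=\gamma/(Cm^{\nu+3})$, with $C$ large. By Cauchy's estimates, $g$, $\psi$ and $\widetilde\psi$ are bounded by $\vartheta r/(100m)$ on the bidisc of radius $\vartheta r$. Hence $|g'|\le r'$ on the bidisc of radius $r'=\vartheta r(1-\frac1{2m})$, which $\mathrm{id}+\psi$ maps into the original one.

We iterate with $m=1,2,4,\dots$. The radii stay above $\gamma^2/C$, so we obtain a linearization $\Psi$, tangent to the identity and uniformly bounded on the bidisc of that radius. On a bidisc of radius $\gamma^4/C$, its derivative is close to the identity and its inverse is defined. The form $\Psi^*(dz\wedge dw)$ is $\Lambda$-invariant, so it equals $a'(zw)\,dz\wedge dw$ for a function $a$ with $a(0)=0$. Then $J=a(zw)\circ\Psi^{-1}$, and Cauchy's estimates conclude. ∎

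# Part II. Resonances

## 3. Isochronous series

Consider a series $P=r^2+\sum_{n\ge3}P_n(X)r^n$, where the $P_n$ are Laurent polynomials over a field of characteristic zero. The equation $P=\rho^2$ has a unique formal solution $r=\rho+O(\rho^2)$. We say that $P$ is *isochronous* if the constant term of $r^2$ with respect to $X$ is $\rho^2$. This is a system of polynomial identities over $\mathbb Q$ in the coefficients of $P$. It is preserved by the rescalings $P\mapsto a^{-2}P(ar,X)$.

Over $\mathbb C$ or $\mathbb C((\tau))$, we say that $P$ is *admissible* if, for every $n$, the coefficients of $X^j$ and $X^{-j}$ in $P_n$ are complex conjugate and vanish for $|j|>n/5$.

### 3.1. The polynomial case

We use the following consequence of the norm estimates of Hodge theory.

> **[Sc, (6.6)]** *Let $(C_E)$ be a smooth projective family of curves over a punctured neighbourhood of $E=\infty$. Let $\gamma_E\in H_1(C_E,\mathbb Z)$ be locally constant on a sector. Then, for large $E$ in the sector and every holomorphic form $\eta$ on $C_E$,*
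> $$\Big|\int_{\gamma_E}\eta\Big|^2\le C\log|E|\int_{C_E}|\eta|^2 .$$

**Proposition 3.1.1.** *An admissible polynomial $P\in\mathbb C[X,X^{-1}][r]$ of degree $D\ge3$ in $r$ is not isochronous.*

**Proof.** Suppose that it is. If $P$ were independent of $X$, we would have $P=r^2$. Hence $P=\sum_{|j|\le d}c_j(r)X^j$, with $c_dc_{-d}\ne0$ and $1\le d\le D/5$. On $\mathbb C\times\mathbb C^*$ we set
$$\omega=2r\,dr\wedge\frac{dX}X,\qquad v(R)=\int_{|P|\le R}|\omega|^2 .$$

*Step 1: lower bound.* Let $\eta_E=\omega/dP$ on the curve $P=E$. For small $E>0$, let $\gamma_E$ be the loop on this curve given by $|X|=1$ and $r=\sqrt E+\cdots$. By isochronicity,
$$\int_{\gamma_E}\eta_E=\frac d{dE}\int_{\gamma_E}r^2\,\frac{dX}X=2\pi i .$$
Outside a finite set of values of $E$, the map $P$ is a locally trivial fibration, and the compactified fibres $C_E$ form a smooth projective family. We continue $\gamma_E$, and with it the identity above, to a sector at infinity.

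If $\eta_E$ is square integrable, it extends holomorphically to $C_E$. So in every case $\int|\eta_E|^2\ge1/(C\log|E|)$ on the sector. By Fubini's theorem,
$$v(R)\ge R^2/(C\log R).$$

*Step 2: upper bound for $|r|\le AR^{1/D}$.* Here $A$ is a large constant. Let $\mu$ be the measure $|dX/X|^2$. In this region all the $c_j(r)$ are $O(R)$. Hence $|P|\le R$ implies $|X|^{\pm1}\le\max(1,CR/|c_{\pm d}(r)|)$. For fixed $r$, the $\mu$-measure of $\{|P|\le R\}$ is therefore at most
$$C\big(\log R+\log^+|c_d(r)|^{-1}+\log^+|c_{-d}(r)|^{-1}\big).$$
Integrating against $|r\,dr|^2$, we find a contribution $O(R^{4/D}\log R)$.

*Step 3: upper bound for $|r|\ge AR^{1/D}$.* By admissibility, there is $j$ such that both $c_j$ and $c_{-j}$ have degree $D$. Thus $\max_i|c_i(r)X^i|\ge|r|^D/C$ for all $X$. Let $X_1,\dots,X_l$, with $l\le2d$, be the nonzero roots of $P(r,\cdot)$. Then $|P|\le R$ implies
$$\prod_{i=1}^l\frac{|X-X_i|}{|X|+|X_i|}\le\frac{|P(r,X)|}{\max_i|c_i(r)X^i|}\le\frac{CR}{|r|^D}.$$
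The right side is small, since $A$ is large. So some $X/X_i$ lies within $C(R/|r|^D)^{1/(2d)}$ of $1$, and the $\mu$-measure is at most $C(R/|r|^D)^{1/d}$. Since $D/d>4$, this region contributes $O(R^{4/D})$.

Steps 2 and 3 give $v(R)=O(R^{4/3}\log R)$, which contradicts Step 1. ∎

### 3.2. A divisibility property

**Corollary 3.2.1.** *Let $Q=\kappa r^2+\sum_{n\ge3}Q_n(X)r^n$ have coefficients in $\mathbb C[[\tau]]$, with $\kappa\neq0$. If $Q/\kappa$ is admissible and isochronous, its coefficients lie in $\mathbb C[[\tau]]$.*

**Proof.** Otherwise $\sigma=\sup_n\big(-\operatorname{ord}_\tau(Q_n/\kappa)\big)/(n-2)$ is positive. The numerators are at most $\operatorname{ord}_\tau\kappa$, so the supremum is attained, and only for finitely many $n$. The series $\tau^{-2\sigma}Q(\tau^\sigma r,X)/\kappa$ then involves only nonnegative powers of $\tau$. Its value at $\tau=0$ is an admissible isochronous polynomial of degree at least $3$, which contradicts (3.1.1). ∎

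## 4. Absence of poles at the real resonances

### 4.1. The zero level

Let $\Delta$ be a closed disc in $\{\operatorname{Re}\alpha>0\}$, centred at a real irrational number $\alpha_0$, and containing no rational number of denominator less than $15$. A *real family* is a function $H^\alpha=\alpha I_1-I_2+O_3$, holomorphic near $\Delta\times\{0\}$ and real for real arguments. Its *centre* is $H^{\alpha_0}$. It has twist order at least $k$ if this holds for every real irrational $\alpha\in\Delta$.

**Proposition 4.1.1.** *For a real family of twist order at least $1$, the coefficients of $S^{(0)}$ are holomorphic on $\Delta$.*

**Proof.** They are meromorphic, with poles only at rational points. Let $p/q\in\Delta$ be in lowest terms and set $\tau=\alpha-p/q$. We take $h=0$ and regard $K$ as a series over $\mathbb C[[\tau]]$.

We make a formal change of variables
$$I=I'+T_\theta,\qquad \psi=\theta+T_{I'},\qquad K'(I',\psi,\varphi)=K(I,\theta,\varphi)-T_\varphi,$$
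where $T=\sum_{n\ge3}T_n(\theta,\varphi)I'^{\,n/2}$ is real. The divisor $m_2-\alpha m_1$ is a unit of $\mathbb C[[\tau]]$ unless $(m_1,m_2)\in\mathbb Z(q,p)$. So we can choose $T$ over $\mathbb C[[\tau]]$, order by order, in such a way that
$$K'=\frac pqI'+Q,\qquad Q=\tau r^2+\sum_{n\ge3}Q_n(X)r^n,\qquad r^2=I',\quad X=e^{i(q\psi+p\varphi)}.$$
The bound $3(n-2)$ on the degree is preserved at each order. Since $q\ge15$, the series $Q/\tau$ is admissible.

Let $(S',F')$ be the formal solution of (HJ) for $K'$ over $\mathbb C((\tau))$. Set $I'=c+S'_\psi$, and express $I'$ and $\psi$ in terms of $(\rho,\theta,\varphi)$. The identity
$$I\,d\theta+K\,d\varphi=I'd\psi+K'd\varphi+d(T-I'T_{I'})$$
shows that $S'+T+(c-I')T_{I'}$ solves (HJ) for $K$, with the same constant $F'$. By uniqueness, it equals $S^{(0)}$ up to its mean, and $F'=F(c,0)=\alpha c$. These substitutions involve no division by $\tau$, so it suffices to prove that $S'$ has no pole.

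By construction, $S'$ depends on the angles only through $X$. Hence $S'_\varphi=(p/q)S'_\psi$, and (HJ) becomes
$$Q/\tau=c\qquad\text{at}\qquad r^2=c+S'_\psi .$$
Since $S'_\psi$ has mean zero, $Q/\tau$ is isochronous. By (3.2.1) its coefficients lie in $\mathbb C[[\tau]]$. The same then holds for the solution $r^2$, and so for $S'$. ∎

### 4.2. Periodic orbits

**Proposition 4.2.1.** *Let $f_\tau$ be a holomorphic family of area-preserving germs fixing $0$, defined near $\tau=0$ and real for real $\tau$. Suppose that $\beta(\tau)$ is not constant, that $\beta(0)=p/q$ in lowest terms with $q\ge5$, and that $f_\tau$ is twistless whenever $\beta(\tau)\notin\mathbb Q$. Then the coefficients of the action have no pole at $\tau=0$.*

**Proof.** Let $R$ be the rotation of angle $2\pi p/q$. We use the Birkhoff–Takens normal form [Ta]. After a formal area-preserving change of variables over $\mathbb R[[\tau]]$, the linear part of $f$ is a rotation and $f$ commutes with $R$. With the appropriate orientation, the logarithm of $R^{-1}f$ converges in the $(\tau,z,w)$-adic topology. It is the vector field of a real $R$-invariant Hamiltonian
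$$Q=\kappa zw+\cdots,\qquad \kappa=\pm2\pi(\beta-p/q).$$
In the variables $r=\sqrt{zw}$ and $X=e^{iq\theta}$, the series $Q/\kappa$ is admissible.

Over $\mathbb C((\tau))$, an $R$-equivariant Birkhoff normalization of $Q$ also normalizes $f$. Since $f$ is twistless, we get $Q=\kappa J$. Now an action is isochronous. For real jets this says that $\{J\le c\}$ has area $2\pi c$, and the resulting polynomial identities hold over any field of characteristic zero. We conclude by (3.2.1). ∎

# Part III. The stability theorem

## 5. Deformation of an algebraic Hamiltonian

### 5.1. Moving the frequency

Algebraicity of $H$ enters only through the next lemma.

**Lemma 5.1.1.** *An algebraic Hamiltonian $(*)$ with transcendental ratio $\alpha_0$ and twist order $k$ is the centre of a real family of twist order at least $k$.*

**Proof.** By the Artin–Mazur theorem [BCR, 8.4.4], $H$ is the first component of the implicit function defined by a real polynomial system $\mathcal G(x,y,Y)=0$, where $\mathcal G(0)=0$ and $\partial_Y\mathcal G(0)$ is invertible. Let $\mathbb K\subset\mathbb R$ be the field generated by $\alpha_0$ and the coefficients of $\mathcal G$.

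Complete $\alpha_0$ to a transcendence basis $(\alpha_0,t_2,\dots,t_d)$ of $\mathbb K$, and choose a primitive element over the field it generates. We keep the $t_i$ fixed and let $\alpha$ vary near $\alpha_0$. The primitive element is a simple root of its minimal polynomial, so it continues to a holomorphic function of $\alpha$, real on the real axis. This defines a ring homomorphism $\iota$ from $\mathbb K$ to the germs of real analytic functions at $\alpha_0$, such that $\iota(\alpha_0)=\alpha$ and $\iota(a)(\alpha_0)=a$.

On a small disc $\Delta$, the system $\iota(\mathcal G)=0$ defines a real family $H^\alpha=\iota(H)$. The coefficients of $F$ are rational expressions over $\mathbb Q$ in those of $H$. Hence $F^\alpha=\iota(F)$, and the coefficients which vanish at $\alpha_0$ vanish identically. ∎

### 5.2. A maximum principle

**Lemma 5.2.1.** *Let $u$ be holomorphic near $\Delta$, with values in a Banach space. If $\|u(\alpha)\|\le(C/|\operatorname{Im}\alpha|)^n$ on $\partial\Delta$, then $\|u(\alpha_0)\|\le(2C/d)^n$, where $d$ is the radius of $\Delta$.*

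**Proof.** The function $\log\|u\|$ is subharmonic, and the mean of $\log|\operatorname{Im}\alpha|$ on $\partial\Delta$ is $\log(d/2)$. ∎

## 6. First integrals on the energy levels

### 6.1. Statement

**Proposition 6.1.1.** *Let $H$ be a real analytic Hamiltonian $(*)$ satisfying one of the following conditions:*

*(a) $\alpha$ is Diophantine and $k\ge1$;*

*(b) $\alpha$ is Diophantine and $k=\infty$;*

*(c) $H$ is the centre of a real family of infinite twist order.*

*Then there is a holomorphic germ $J_0=I_1+O_3$ which is a first integral on $\{H=0\}$. In cases (b) and (c), for $h$ in a dense subset of an interval $(-h_0,0)$, the level $\{H=h\}$ has a first integral $J_h$. These functions are holomorphic on a fixed neighbourhood of $0\in\mathbb C^4$, and tend uniformly to $J_0$ as $h\to0$.*

The real periodic orbit of the level $h<0$ shrinks to the origin with $h$. We replace it by homotopic complex loops of fixed size, along which the estimates are uniform.

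### 6.2. Proof of (6.1.1)

*Step 1: the holonomy maps.* Since $\alpha\notin\mathbb Z$, Lyapunov's theorem [SM, §16] provides a real analytic invariant surface $\Pi$ tangent to the plane of $(z_2,w_2)$. In case (c) it depends holomorphically on $\alpha$, because the majorant proof is uniform on $\Delta$. After a real symplectic change of variables tangent to the identity, we may assume that $\Pi=\{z_1=w_1=0\}$. We set
$$H_\varepsilon=\varepsilon^{-2}H(\varepsilon z,\varepsilon w),\qquad s=z_2+w_2,\qquad t=z_2-w_2 .$$
For small $\varepsilon,e,z_1,w_1$, let $V_e$ be the part of $\{H_\varepsilon=e\}$ where $|s|<2$ and $|t|<3$. By Weierstrass preparation, it is defined by a monic quadratic equation in $t$, close to $t^2=s^2-4(\alpha I_1-e)$.

Over the annulus $\frac12<|s|<2$, it has two sheets $t=t^\pm\approx\pm s$, on which $\dot s\approx it\neq0$. Following the complex orbits over the circle $|s|=1$ gives two holonomy germs $f^\pm$ in the variables $(z_1,w_1)$, on the section $s=1$. They fix $0$, preserve $dz_1\wedge dw_1$, and are linear for $\varepsilon=0$. They are holomorphic in all the parameters and bounded on a fixed bidisc.

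For $e\ne0$, the curve $\Pi\cap V_e$ is an annulus and is a single complex orbit. Each of the two lifts of $|s|=1$ generates its fundamental group. So does the real periodic orbit, when the parameters are real and $e<0$. In particular $f^+$ and $f^-$ have the same eigenvalues $e^{\pm2\pi i\beta}$. Here $\beta=\alpha+O(\varepsilon)$, and $\beta$ is real for real parameters.

*Step 2: the twist.* Fix a real irrational $\alpha$, and fix $e$. The Birkhoff coefficients of $f^\pm$ are holomorphic near $\varepsilon=0$. A normalization of order $M$, rescaled, is $\mathrm{id}+O(\varepsilon)$. It conjugates $H_\varepsilon$ to a function of $(I_1,I_2)$, up to $O(\varepsilon^{M-1})$. For a function of the actions, the rotation number of the holonomy is the slope of the level curve.

Since $M$ is arbitrary, the Taylor expansion in $\varepsilon$ of the series $b$ of §2.1 is $\partial_cF(\varepsilon^2J,\varepsilon^2e)$, up to the choice of signs. Therefore $\beta=\alpha$ when $e=0$. By analytic continuation, $f^\pm$ are twistless for $e=0$ if $k\ge1$, and for all parameters with $\beta\notin\mathbb Q$ if $k=\infty$.

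*Step 3: a formal integral.* Suppose that $\beta\notin\mathbb Q$. Let $J^\pm$ be the action of $f^\pm$, with the sign which gives $z_1w_1$ at $\varepsilon=0$. Transported along the orbits, it becomes a formal series in $(z_1,w_1)$, with single-valued coefficients on $\frac12<|s|<2$. We define two series $A,B$ of the same type by $J^\pm=A+Bt^\pm$.

*The coefficients of $A$ and $B$ extend holomorphically to $|s|<2$.* Indeed, for $e\ne0$ the series $J^+$ continues to a single-valued formal function along the whole annulus $\Pi\cap V_e$. On the other sheet it equals $\pm J^-$. The sign is $+$, as one sees on the quadratic part by letting $\varepsilon$ tend to $0$. The structure sheaf of $V_e$ is free over the functions of $(z_1,w_1,s)$, with basis $1,t$, and this proves the claim for $e\neq0$. This argument does not require $f^\pm$ to be twistless. Each coefficient is holomorphic in $e$ near $0$, so the claim holds for $e=0$ as well.

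For $e=0$, the series $A+Bt$ has order $2$ in $(z_1,w_1)$. Its quadratic part at the origin is invariant under the linear flow, hence is a multiple of $I_1$. The factor tends to $1$ as $\varepsilon\to0$. *From now on we fix a small real $\varepsilon>0$, for which this factor is nonzero for the given $H$.*

*Step 4: absence of poles.* Near real parameters with $e<0$, the germs $f^\pm$ are conjugate to the return map of the real periodic orbit, or to its inverse. The conjugacy preserves area and is holomorphic in the parameters. Suppose that $k=\infty$ and that we vary one parameter, along which $\beta$ is not constant. By (4.2.1), the coefficients of $J^\pm$ have no pole at such real points.

*Step 5: estimates.* We claim that the coefficients of order $n$ of $J^\pm$ on the section $s=1$ are bounded by $C^n$. This is claimed for $e=0$ in case (a), and uniformly for small real $e\le0$ in cases (b) and (c).

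In case (a), and in case (b) when $\beta$ does not depend on $e$, it follows from (2.2.1).

In case (c), fix $e<0$ and let $\alpha$ vary. The function $\beta-\alpha$ is small near $\Delta$ and real on the real axis, so $|\operatorname{Im}\beta|\ge\frac12|\operatorname{Im}\alpha|$. All the resonances are therefore real, and by Step 4 the coefficients are holomorphic on $\Delta$. We apply (2.2.1) on $\partial\Delta$, with $\gamma=|\operatorname{Im}\beta|$ and $\nu=0$, and then (5.2.1). The bound passes to $e=0$ by continuity.

There remains case (b) with $\beta$ non-constant. Write $\beta=\alpha+a\zeta^j$, where $a\in\mathbb R^*$ and $\zeta=-e+O(e^2)$ is a real local coordinate. Choose a Diophantine number $\alpha'$ close to $\alpha$, with $(\alpha'-\alpha)/a>0$. Let $\mathcal D$ be the closed square having the segment between $\alpha$ and $\alpha'$ as a diagonal. The principal $j$-th root makes $e$ a continuous function of $\beta\in\mathcal D$. It is holomorphic inside $\mathcal D$, and real and negative on the open diagonal.

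By Step 4, the coefficients of $J^\pm$ are holomorphic inside $\mathcal D$ and continuous on $\mathcal D$. On the two sides through $\alpha$ we have $|\beta-x|\ge|\alpha-x|/\sqrt2$ for every real $x$, and similarly at $\alpha'$. So (2.2.1) applies uniformly on $\partial\mathcal D$, and the maximum principle gives the claim.

*Step 6: conclusion.* Transport along $|s|=1$ preserves bounds of the form $C^n$. Hence they hold for $A$ and $B$ on $|s|=1$, and by Step 3 on $|s|\le1$. Thus $A+Bt$ converges on a fixed neighbourhood of the origin, and is a first integral on $V_e$.

In cases (b) and (c), the values of $e$ with $\beta\notin\mathbb Q$ are dense. Each coefficient is continuous at $e=0$, so the uniform bounds give uniform convergence as $e\to0$. It remains to undo the scaling and divide by the factor found in Step 3. ∎

## 7. Proof of Theorem 2

### 7.1. Convergence on the zero level

**Proposition 7.1.1.** *If $H$ is algebraic and $k\ge1$, then $S^{(0)}$ converges.*

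**Proof.** Suppose first that the ratio $\alpha_0$ is transcendental, and consider the family of (5.1.1). For $h=0$, write $S^{(0)}_\theta=cv$ with $v=\sum_{n\ge1}v_n\rho^n$. Equation (HJ) gives
$$v=\mathcal T\Big(\sum_{n\ge3}K_n(0,\theta,\varphi)\,\rho^{n-2}(1+v)^{n/2}\Big),$$
where $\mathcal T$ kills the constants and multiplies the mode $(m_1,m_2)$ by $m_1/(m_2-\alpha m_1)$.

For non-real $\alpha$, the norm of $\mathcal T$ on the Banach algebra defined by $\|\cdot\|$ is at most $1/|\operatorname{Im}\alpha|$. For $|\rho|\le|\operatorname{Im}\alpha|/C$, the right side is therefore a contraction of the ball $\|v\|\le\frac12$, holomorphic in $\rho$. It follows that $\|v_n\|\le(C/|\operatorname{Im}\alpha|)^n$. By (4.1.1) and (5.2.1), $v$ converges at $\alpha_0$. So does $S^{(0)}_\varphi=K-\alpha c$, and hence $S^{(0)}$.

If the ratio is algebraic, it is Diophantine by Liouville's theorem, and (6.1.1) applies. On the zero level, $\operatorname{Re}J_0=r^2(1+O(r))$. Its level sets are invariant graphs over $\mathbb T^2$, depending analytically on the square root of its value. Parametrized by the mean $c$ of $I$, they give a solution of (HJ) which is analytic in $\rho$. By uniqueness it is $S^{(0)}$. ∎

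### 7.2. The motion on the tori

The graphs $I=c+S^{(0)}_\theta$, for small $c>0$, foliate a punctured neighbourhood of the origin in $\{H=0\}$. On them the motion is given by the vector field
$$\mathcal L=\partial_\varphi-K_I(c+S^{(0)}_\theta,\theta,\varphi;0)\,\partial_\theta .$$
Set $\psi=\theta+S_c^{(0)}=\theta+O(\rho)$. Differentiating (HJ) with respect to $c$, and using $F(c,0)=\alpha c$, we find $\mathcal L\psi=-\alpha$. Thus $\mathcal L=\partial_\varphi-\alpha\partial_\psi$ in the coordinates $(\psi,\varphi)$. This proves Theorem 2. ∎

## 8. Proof of stability

We prove the implication 2) ⇒ 1) of Theorem 1. By continuous dependence on initial conditions, it suffices to confine a dense set of orbits.

### 8.1. Finite twist order

**Lemma 8.1.1.** *Let $H$ be algebraic with $k<\infty$, and suppose that 2) holds. Then $S^{(m)}$ converges for all $m<k$.*

**Proof.** For $k\le1$ there is nothing to add to (7.1.1). For $k\geq2$, the number $\alpha$ is not a Cremer number, so $|m_2-\alpha m_1|\ge C^{-|m_1|-|m_2|}$ for $(m_1,m_2)\ne0$.

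We argue by induction on $m$, with $1\le m<k$. The coefficient of $h^m$ in (HJ) expresses $\mathcal LS^{(m)}$ in terms of $K$, the affine function $F^{(m)}$ and the $S^{(j)}$ with $j<m$. So $\mathcal LS^{(m)}$ is a convergent element of $\mathcal P$.

The coefficient of $\rho^n$ in $S_c^{(0)}$ has degree at most $3n$. Hence the change of angle $\theta\mapsto\psi$ and its inverse preserve $\mathcal P$, and they preserve convergence. In the coordinates $(\psi,\varphi)$, the coefficient of $\rho^n$ has degree $O(n)$, so inverting $\mathcal L$ multiplies its norm by at most $C^n$. Thus $S^{(m)}$ converges up to a series in $\rho$ alone. That series converges too, since $S^{(m)}$ has mean zero in $(\theta,\varphi)$. ∎

We recall the small twist theorem.

> **[M2], [SM, §§32–34]** *For every $\sigma>0$ there is $\epsilon>0$ with the following property. Let $\omega\in\mathbb R$ and $0<|\delta|\le1$. Suppose that the real analytic map*
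> $$(\psi,y)\longmapsto(\psi+\omega+\delta y+\delta f,\ y+\delta g)$$
> *has the intersection property, and that $|f|,|g|\le\epsilon$ on the complex $\sigma$-neighbourhood of $\mathbb T\times[1,2]$. Then it has an invariant graph in $\mathbb T\times[1,2]$.*

Modulo affine terms, $F^{(k)}=\gamma c^l+O(c^{l+1})$, with $l\ge2$ and $\gamma\ne0$. We set
$$\Sigma=\sum_{m<k}h^mS^{(m)}+h^kS^{(k)}_{\le2l},$$
where the last series is truncated after $\rho^{2l}$. By (8.1.1), $\Sigma$ is analytic for small $c>0$. The change of variables $I=c+\Sigma_\theta$, $\psi=\theta+\Sigma_c$ transforms $K$ into
$$K-\Sigma_\varphi=a_0(h)+a_1(h)c+h^k\big(\gamma c^l+O(\rho^{2l+1})\big)+O(h^{k+1}).$$

Fix a small $\mu>0$ and put $c=\mu y$. Once $h$ is small in terms of $\mu$, the change of variables is close to the identity on a fixed complex neighbourhood of $\mathbb T^2\times[1,2]$. Up to a constant, the Hamiltonian in $(\psi,y)$ is
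$$a_1(h)y+h^k\mu^{l-1}\big(\gamma y^l+E\big),\qquad E=O(\sqrt\mu)+O_\mu(h).$$
Its period map is exact, so it has the intersection property. Taking $y^{l-1}$ as the radial coordinate, it has the form required by the small twist theorem, with $\delta=-2\pi l\gamma h^k\mu^{l-1}$.

We choose first $\mu$, and then $h_0$, small enough. For $0<|h|<h_0$, the level $H=h$ then contains an invariant torus separating $\{I_1=\mu/4\}$ from $\{I_1=4\mu\}$. Near the origin we have $I_2\le(2\alpha+1)I_1+2|H|$. So an orbit of nonzero energy starting close enough to the origin stays in $\{I_1+I_2\le C\mu\}$. Since $\mu$ is arbitrarily small, the origin is stable.

### 8.2. Infinite twist order

By Liouville's theorem or by (5.1.1), we are in case (b) or (c) of (6.1.1). Let $\mathbb S$ be a small real sphere centred at the origin. On the zero level, $I_1$ is comparable with $I_1+I_2$, so $|J_0|\ge2a>0$ on $\mathbb S\cap\{H=0\}$.

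For small $h<0$ in the dense set of (6.1.1), we then have $|J_h|>a$ on $\mathbb S\cap\{H=h\}$. On the other hand, $|J_h|<a$ on a fixed small ball. Orbits of energy $h$ starting in this ball therefore never meet $\mathbb S$, in either direction of time.

For $h>0$, we exchange the indices and replace $H$ by $-H/\alpha$. The new Hamiltonian is algebraic, of the form $(*)$ with ratio $1/\alpha$. Its twist order is still infinite, because this condition says that the level curves of $N$ are straight lines. The same argument applies, and the origin is stable. ∎

# Part IV. Optimality

## 9. Examples of unstable equilibria

In Fayad's examples [F], a third action serves as a small coupling constant for a nearly resonant pair of oscillators. Below, a power of the energy plays this role.

### 9.1. The Hamiltonians

Let $W_j=(1-x_jy_j)^2+y_j^4$ and $g_j=-iz_j^2/(1-iI_j)$. We have $W_j=|1-iI_j+iz_j^2|^2$ and $|g_j|^2=I_j^2/(1+I_j^2)$. Hence $1/W_j$ is a Poisson kernel:
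$$\frac1{W_j}=\frac{1-|g_j|^2}{|1-g_j|^2}=1+2\operatorname{Re}\sum_{n\ge1}g_j^n .$$
In particular, $G=1/(W_1W_2)$ has mean $1$ on every torus where $I_1$ and $I_2$ are constant.

For $m\ge1$ and $\kappa\in\mathbb R$, we define an algebraic Hamiltonian $H$ of the form $(*)$ by
$$\alpha I_1-I_2=H+H^m(G-1)+\kappa H^{m+1}I_1^2 .$$
For $m=1$ and $\kappa=0$, it is the polynomial $(\alpha I_1-I_2)W_1W_2$.

We have $K=\alpha I-h-h^m(G-1)|_{I_2=\alpha I}+O(h^{m+1})$. Taking means in (HJ) gives $F=\alpha c-h+O(h^{m+1})$, and shows that $F^{(m+1)}+\kappa c^2$ does not depend on $\kappa$. The twist order is therefore exactly $m+1$, except for at most one value of $\kappa$.

### 9.2. Instability

**Proposition 9.2.1.** *If $\alpha$ is a Cremer number, the origin is unstable for all these Hamiltonians.*

**Proof.** Fix a small ball $\mathbb B$ on which $|g_j|\le1/10$. Let $h>0$ and $\delta=h^m$. Let $p/q$ be a convergent of $\alpha$, and set $\tau=\alpha-p/q$ and $L=(p/q)I_1-I_2$. Up to a positive change of time, the orbits of $H$ on the level $h$ are orbits of
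$$Q=L+\tau I_1-\delta G-\kappa\delta hI_1^2 .$$

The flow of $L$ is isometric and has period $2\pi q$. It preserves $\zeta=g_1^qg_2^p$, and the average of $G$ along it is
$$\overline G=1+2\operatorname{Re}\frac\zeta{1-\zeta}.$$
Integrating along this flow, we write $G-\overline G=\{\chi,L\}$, where $\chi$ has $C^2$ norm $O(q)$ on $\mathbb B$.

Let $u=\operatorname{Im}\zeta$, whose $C^2$ norm is bounded independently of $q$, and let $U=u+\delta\{u,\chi\}$. By the Jacobi identity,
$$\{U,Q\}=\delta\{\overline G,u\}+O\big(q(|\tau|+\delta h)\big).$$
The modulus of $\zeta$ depends only on the actions. Its argument is $2q\theta_1+2p\theta_2$ plus a function of the actions. Hence
$$\{\overline G,u\}=2\operatorname{Re}\frac1{(1-\zeta)^2}\cdot|\zeta|^2\left(\frac{2q^2}{I_1(1+I_1^2)}+\frac{2p^2}{I_2(1+I_2^2)}\right)\ge|\zeta|^2 .$$

Fix an arbitrarily small $a>0$, and set $\nu=a^{2(p+q)}$ and $h=\nu^3$. Since $\alpha$ is a Cremer number, there are arbitrarily large $q$ with $|\tau|\le\nu^{3m+3}=\delta\nu^3$. For such $q$, we have $|U-u|\le\nu/4$ on $\mathbb B$. Wherever $U\ge\nu/2$, we then have $|\zeta|\geq\nu/4$ and
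$$\{U,Q\}\ge\delta\big(\nu^2/16-Cq\nu^3\big)\ge\delta\nu^2/32 .$$

The set $\{H=h,\ I_1=a\}$ is a graph over $\mathbb T^2$ on which $I_2/a$ is close to $\alpha$. It contains a point with $\arg\zeta=\pi/2$, and there $u=|\zeta|\ge\nu$. Along the orbit of this point, $U$ increases at least linearly as long as the orbit remains in $\mathbb B$. Since $U$ is bounded on $\mathbb B$, the orbit leaves $\mathbb B$. ∎

Taking $m=k-1$ and a suitable $\kappa$ gives the implication 1) ⇒ 2) of Theorem 1. Taking $m=1$ and $\kappa=0$ gives, together with §8, the assertion on polynomials.
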